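# The Nelder–Mead method can fail on a strictly convex quadratic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the standard Nelder–Mead method, started from a nondegenerate simplex, can converge to a non-minimizing point of f(x) = |x|². This happens in every dimension from 20 to 45. In these dimensions it also happens for every C² function with bounded sublevel sets. A second construction gives, in every dimension n ≥ 3, a C^∞ strongly convex function on which the method never approaches the minimizer and the simplices never shrink. Thus the known two-dimensional convergence theorems extend to no higher dimension. All proofs can be checked by hand.

## 1. Introduction

### The algorithm

We use the Nelder–Mead method [1] with its standard coefficients, as specified in [2], in exact arithmetic. Order the vertices of a nondegenerate simplex in ℝⁿ so that the values fᵢ = f(xᵢ) satisfy f₁ ≤ … ≤ fₙ₊₁. Put

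$$c=\frac1n\sum_{i=1}^n x_i,\qquad x_r=2c-x_{n+1},\qquad f_r=f(x_r).$$

One step replaces the worst vertex xₙ₊₁ as follows.

- *Reflection.* If f₁ ≤ f_r < fₙ, accept x_r.
- *Expansion.* If f_r < f₁, accept the better of x_r and 3c − 2xₙ₊₁.
- *Outside contraction.* If fₙ ≤ f_r < fₙ₊₁, accept (3c − xₙ₊₁)/2, provided its value is at most f_r.
- *Inside contraction.* If f_r ≥ fₙ₊₁, accept (c + xₙ₊₁)/2, provided its value is less than fₙ₊₁.

If a contraction is rejected, the simplex is shrunk towards x₁. Shrink steps and tie-breaking rules play no role below.

### What was known

Lagarias, Reeds, Wright and Wright [2] studied strictly convex functions with bounded level sets. For n = 1 they proved convergence to the minimizer. For n = 2 they proved that the diameters tend to zero and that the vertex values have a common limit.

Lagarias, Poonen and Wright [4] studied the *restricted* method, which omits expansions. For n = 2 they proved that it converges to the minimizer of every C² function with positive definite Hessian and bounded level sets.

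McKinnon [3] constructed strictly convex functions on ℝ², with up to three continuous derivatives, on which the method converges to a non-stationary point. At that point their Hessian is singular or does not exist. They are described in [4] as the "nicest" functions known to cause this failure, and they remain the standard counterexamples [5, 6]. Han and Neumann [7] studied the effect of dimension on the rate of convergence for |x|². Galántai [8] studied convergence and failure modes through matrix products.

Whether the method always finds the minimizer of a strictly convex quadratic is a long-standing question, raised already for the plane in [2, 3]. To my knowledge, no counterexample was known in any dimension, either for quadratics or for C² functions with positive definite Hessian and bounded level sets.

### What is new

**Theorem 1.** *Let 20 ≤ n ≤ 45, and let f: ℝⁿ → ℝ be C² near a point p with ∇f(p) ≠ 0. Suppose that ∇²f(p) is positive definite on some two-dimensional subspace of ∇f(p)^⊥. Then there is a nondegenerate initial simplex from which the method performs only outside contractions and all vertices converge to p.*

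**Corollary 2.** *Let 20 ≤ n ≤ 45.*

1. *For every strictly convex quadratic on ℝⁿ, including |x|², every non-minimizing point is the limit of a run from a nondegenerate simplex.*
2. *For every nondegenerate initial simplex, there is a strictly convex quadratic on which the method converges to a non-minimizing point.*
3. *For every C² function on ℝⁿ with bounded sublevel sets, some run from a nondegenerate simplex converges to a non-stationary point.*

**Theorem 3.** *For every n ≥ 3 there is a compactly supported C^∞ function Φ on ℝⁿ with ∇Φ(0) ≠ 0, and an initial simplex, with the following property. For every ε > 0, the method applied to*

$$f_\varepsilon(x)=|x|^2+\varepsilon\Phi(x)$$

*performs only reflections. Every simplex of the run is regular with unit edges, and its best vertex is the non-stationary point 0. The best value is always 0, and all other vertex values are at least 1.*

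For small ε the function f_ε is strongly convex, and its minimizer x_ε satisfies 0 < |x_ε| < 1/2. The vertices therefore stay a positive distance from x_ε. No expansion is ever attempted, so the run is also a run of the restricted method. Hence the two-dimensional theorems of [2] and [4] quoted above are false in every dimension n ≥ 3.

### The idea

Theorem 1 follows the approach of Diaconis and Miclo [9] to barycentric subdivision. They extend the process to *flat* triangles and analyse the flat dynamics. They then use the rate of attraction to flatness to transfer the conclusions to genuine triangles.

Here the flat process is a Nelder–Mead run whose n + 1 vertices lie on a planar logarithmic spiral, shrinking by a factor ρ per step. We show that all transverse modes decay faster than ρᵏ, and that one of them decays faster than ρ²ᵏ. We point that mode along the gradient. The lifted simplices are then nondegenerate, but the gradient never affects a comparison.

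The use of a linear recurrence to describe a repeated move is due to McKinnon [3]; see also [7, 8]. The comparison of height with squared width is central in [4].

Theorem 3 is proved independently in Section 4.

## 2. Lifting a flat run

Write N = n + 1. Suppose that every step is an outside contraction and that each new vertex is the best one. Then the simplex at time k has vertices v_k, …, v_{k+n}, listed from worst to best, and

$$v_{k+N}=\frac{3}{2n}\sum_{i=1}^n v_{k+i}-\frac12v_k. \tag{1}$$

The reflection point tested at time k is

$$R_k=\frac2n\sum_{i=1}^n v_{k+i}-v_k=\frac{4v_{k+N}-v_k}{3}. \tag{2}$$

The characteristic polynomial of (1) is

$$P(t)=2n\,t^N-3(t+t^2+\dots+t^n)+n .$$

**Proposition 4.** *Let 20 ≤ n ≤ 45. Then P has simple roots $1,\mu,\lambda,\bar\lambda$, with λ non-real and ρ := |λ| < 1, such that:*

- *(i) 0 < μ < ρ²;*
- *(ii) every root other than $1,\lambda,\bar\lambda$ has modulus less than ρ;*
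- *(iii) the number $r=(4\lambda^N-1)/3$ satisfies ρ < |r| < 1.*

We prove this in Section 3. Part (iii) says that the flat sequence v_k = λᵏ ∈ ℂ obeys the Nelder–Mead rules for the function |z|². Parts (i) and (ii) give the transverse rates.

**Proof of Theorem 1.** The real scalar solutions of (1) form a space of dimension N. Choose a basis consisting of the constant sequence 1 and sequences $u^{(1)},\dots,u^{(n)}$, where

$$u^{(1)}_k=\operatorname{Re}\lambda^k,\qquad u^{(2)}_k=\operatorname{Im}\lambda^k,\qquad u^{(n)}_k=\mu^k,$$

and the others belong to the remaining roots of P. By (ii), $u^{(j)}_k=o(\rho^k)$ for j ≥ 3.

Put g = ∇f(p) and H = ∇²f(p). Choose e₁, e₂ ∈ g^⊥ with $e_i^{T}He_j=2\delta_{ij}$. Extend them to a basis e₁, …, eₙ₋₁ of g^⊥, and let eₙ = g. Define

$$v_k=p+\sum_{j=1}^n u^{(j)}_k e_j .$$

This sequence satisfies (1) and converges to p.

The recurrence can be solved both forwards and backwards, so any N consecutive values determine a solution. Hence the matrix with rows $(1,u^{(1)}_i,\dots,u^{(n)}_i)$, for k ≤ i ≤ k + n, is invertible. Thus v_k, …, v_{k+n} are affinely independent for every k.

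By (i) and (ii),

$$g\cdot(v_k-p)=|g|^2\mu^k=o(\rho^{2k}),$$

$$v_k-p=(\operatorname{Re}\lambda^k)e_1+(\operatorname{Im}\lambda^k)e_2+o(\rho^k).$$

By (2), we also have g·(R_k − p) = o(ρ²ᵏ), and the second formula holds for R_k with rλᵏ in place of λᵏ. Taylor's formula gives

$$f(v_k)-f(p)=\rho^{2k}(1+o(1)),\qquad f(R_k)-f(p)=\rho^{2k}(|r|^2+o(1)).$$

By (iii), there is k₀ such that for all k ≥ k₀,

$$f(v_{k+N})<f(v_{k+n})<\dots<f(v_{k+1})<f(R_k)<f(v_k). \tag{3}$$

So in the simplex v_k, …, v_{k+n} the worst vertex is v_k, and the reflected value lies strictly between the two worst values. The method therefore tries the outside contraction point v_{k+N}, and by (3) accepts it. Start from the simplex with k = k₀ and apply induction. ∎

**Proof of Corollary 2.** Part 1 is immediate. Part 2 follows because the method commutes with invertible affine maps, and any two nondegenerate simplices are affinely equivalent.

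For part 3, choose a with f(a) > min f. The function $f(x)+e^{-|x-a|^2}$ attains its minimum at some point p. That minimum is at most 1 + min f, so p ≠ a. With $\omega=e^{-|p-a|^2}$, the first- and second-order conditions give

$$\nabla f(p)=2\omega(p-a)\ne0,\qquad \nabla^2f(p)\succeq \omega\big(2I-4(p-a)(p-a)^T\big).$$

Thus ∇²f(p) is positive definite on ∇f(p)^⊥, and Theorem 1 applies. ∎

**Remark.** The inequalities (3) are strict, so any finite initial segment of the sequence of moves persists on an open set of initial simplices. Consequently, for every tolerance, a stopping test based on the diameter or on the spread of values stops near p for an open set of initial simplices.

## 3. Proof of Proposition 4

Throughout, n ≥ 20. The bound n ≤ 45 is used only in Step 6.

### Step 1. Identities

Put

$$A=(n+3)t-n,\qquad B=2n+3-2nt,\qquad q_0=1-\frac{1.5}{n+3}.$$

Then

$$(1-t)P(t)=t^NB-A. \tag{4}$$

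For t ∈ ℂ write

$$y=1-|t|^2,\qquad D=|1-t|^2,\qquad M=|B|^2 .$$

Since Re t = 1 − (y + D)/2, for real α and β we have

$$|\alpha t-\beta|^2=(\alpha-\beta)^2-\alpha(\alpha-\beta)y+\alpha\beta D. \tag{5}$$

In particular,

$$M=9+6ny+2n(2n+3)D,\qquad |A|^2=9-3(n+3)y+n(n+3)D .$$

Eliminating D gives 4q₀|A|² = M + 18N(|t|² − q₀). Therefore

$$F:=4q_0\big(|t^NB|^2-|A|^2\big)=(4q_0|t|^{2N}-1)M-18N(|t|^2-q_0). \tag{6}$$

Direct multiplication also gives

$$\operatorname{Im}(A\bar B)=9N\operatorname{Im}t,\qquad -2\operatorname{Re}(A\bar B)=(4N^2+N+4)D-18-3(n-3)y. \tag{7}$$

### Step 2. Estimates on a box

Consider the points $t=|t|e^{i\theta}$ with

$$y=\frac{\kappa}{n+3},\quad 1.37\le\kappa\le1.41,\qquad \theta=\frac{\varphi}{N},\quad 8.9\le\varphi\le8.96 .$$

Put s = 1 − |t| = y/(1 + |t|) and E = N²D. On this box,

$$|t|\ge0.9688,\qquad \frac{0.685}{n+3}\le s\le\frac{0.717}{n+3},\qquad \theta^2\le0.1821 .$$

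Since D = s² + 2|t|(1 − cos θ),

$$|t|\,\varphi^2\Big(1-\frac{\theta^2}{12}\Big)\le E\le0.52+80.3\,|t|. \tag{8}$$

In particular 75.5 ≤ E ≤ 80.9. We also have 7 ≤ 6ny ≤ 8.5 and 3.9 ≤ 2n(2n+3)/N² ≤ 4. Hence

$$M\ge16+3.9E,\qquad 310<M<342. \tag{9}$$

### Step 3. The box contains a root λ

We first find the sign of F on the sides κ = 1.41 and κ = 1.37. We use the bounds

$$\frac{x}{1-x/2}\le-\log(1-x)\le\frac{x}{1-2x/3}\qquad(0\le x\le\tfrac14)$$

and 1.386 < log 4 < 1.387.

For κ = 1.41,

$$-\log(q_0|t|^{2N})\ge\frac{1.5+1.41N}{n+2.3}=1.41-\frac{0.333}{n+2.3}>1.39 .$$

So $4q_0|t|^{2N}<1$. Since |t|² > q₀, this gives F < 0, and also

$$4q_0^{N+1}<1. \tag{10}$$

For κ = 1.37,

$$-\log(q_0|t|^{2N})\le\frac{1.5+1.37N}{n+2}=1.37+\frac{0.13}{n+2}<1.376 .$$

So $4q_0|t|^{2N}>1.01$, and F > 0.01·310 − 18·0.13 > 0.

Next we treat the argument. By (7), we can write arg(A/B) = π − ψ with 0 < ψ < π. Moreover cot ψ = T₁ − T₂, where

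$$T_1=\frac{2\varphi}{9}\Big(1+\frac1{4N}+\frac1{N^2}\Big)\frac{\tan(\theta/2)}{\theta/2},$$

$$T_2=\frac{18+3(n-3)y-(4N^2+N+4)s^2}{18N|t|\sin\theta}.$$

The last two factors of T₁ lie in [1, 1.015] and [1, 1.016] respectively. For T₂, Step 2 gives

$$3\le3(n-3)y\le4.3,\qquad (4N^2+N+4)s^2\le2.1,\qquad 8.3\le N|t|\sin\theta\le8.96 .$$

Consequently

$$\frac{2\varphi}9\le T_1\le1.032\cdot\frac{2\varphi}9,\qquad 0.111\le T_2\le0.15 .$$

Put G = φ + ψ − 3π.

- For φ = 8.9 we get cot ψ > 1.82 > √3. Thus ψ < π/6 < 3π − 8.9, and G < 0.
- For φ = 8.96 we get cot ψ < 1.95. Thus ψ > arctan(1/1.95) > 0.467 > 3π − 8.96, and G > 0.

So F has opposite signs on one pair of opposite sides of the rectangle of parameters (κ, φ), and G has opposite signs on the other pair. By the Poincaré–Miranda theorem, two continuous functions with this property have a common zero.

At that zero, $t^N$ and A/B have the same modulus and the same argument modulo 2π. By (4), this point is a root of P. Call it λ and put ρ = |λ|. Then λ is non-real and q₀ < ρ² < 1.

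### Step 4. The root μ

By (4) and (10),

$$(1-q_0)P(q_0)=6q_0^{N+1}-\tfrac32<0 .$$

Since P(0) = n > 0, there is a root μ with 0 < μ < q₀ < ρ². This proves (i).

By Descartes' rule of signs, P has at most two positive roots, counted with multiplicity. They are therefore μ and 1, and both are simple.

### Step 5. The root λ is simple and dominant

For q > q₀ define

$$h(q)=\frac{4q_0q^N-1}{q-q_0}=4q_0\,\frac{q^N-q_0^N}{q-q_0}-\frac{1-4q_0^{N+1}}{q-q_0}.$$

By (10), h is strictly increasing. By (6), every root t of P with |t|² > q₀ satisfies h(|t|²)M(t) = 18N.

Let t ≠ 1 be a root with |t| ≥ ρ and Im t ≥ 0. We must show that t = λ. By the preceding paragraph and (9),

$$M(t)\le M(\lambda)<342 .$$

By Step 4, t is not a positive real number, so ϑ = arg t lies in (0, π].

Suppose ϑ ≥ 4π/N. The distance from the point 2n + 3 to the ray of argument ϑ is a lower bound for |B|. Hence

$$|B|\ge(2n+3)\sin\frac{4\pi}N\ge42\sin\frac{4\pi}{21}>23,$$

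which contradicts M(t) < 342.

So Nϑ < 4π. By (7), $t^N=A/B$ has positive imaginary part. Two cases remain.

*Case 0 < Nϑ < π.* Regard $d_i=t^{i+1}-t^i$, for 0 ≤ i ≤ n, as vectors in the plane. For i < j,

$$\det(d_i,d_j)=|d_i||d_j|\sin((j-i)\vartheta)>0 .$$

Hence for 1 ≤ k ≤ n,

$$\det(t^k-1,\;t^N-1)=\sum_{i<k\le j}\det(d_i,d_j)>0 .$$

But P(t) = 0 says that $3\sum_{k=1}^n(t^k-1)=2n(t^N-1)$, so these determinants sum to zero. This case is impossible.

*Case 2π < Nϑ < 3π.* On the strip 2π/N < Im ζ < 3π/N define

$$L(\zeta)=N\zeta-\operatorname{Log}\frac{A(e^\zeta)}{B(e^\zeta)} .$$

By (7), A/B lies in the upper half-plane there, so L is holomorphic. Both Log t and Log λ lie in the strip and solve L = 2πi. Differentiating gives

$$L'(\zeta)=N\Big(1-\frac{9e^\zeta}{AB}\Big).$$

Put σ = sin(Im ζ), so that σ ≥ 4/N. We have $|A|\ge(n+3)|e^\zeta|\sigma$ and |B| ≥ (2n+3)σ. Thus $|9e^\zeta/(AB)|<9/32$, and Re L′ > 0.

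Integrating L′ along segments shows that L is injective on the strip. Hence t = λ, which proves (ii). Finally, $t^NB-A=A(e^L-1)$ and L′ ≠ 0, so λ is a simple root.

### Step 6. The reflected point

Take t = λ. From $\lambda^N=A/B$ we get r = ((2n+4)λ − (2n+1))/B. By (5),

$$1-|r|^2=\frac{4N(3y-D)}{M}. \tag{11}$$

*Proof that |r| < 1.* We need E < 3N²y.

- If n ≥ 21, then 3N²y ≥ 4.11(n − 1) ≥ 82.2 > E.
- If n = 20, then ρ ≤ 1 − 0.685/23 < 0.9703, so (8) gives E < 78.5. On the other hand 3N²y ≥ 4.11·441/23 > 78.8.

*Proof that |r| > ρ.* Since 1 − ρ² = y, by (11) we need

$$M+\frac{4ND}{y}>12N .$$

For n ≤ 45,

$$\frac{4ND}{y}=\frac{4(n+3)}{N\kappa}\,E\ge\frac{4\cdot48}{46\cdot1.41}\,E\ge2.96E .$$

If n ≤ 43, then (9) gives

$$M+4ND/y\ge16+6.86\cdot75.5>533>12N .$$

If n is 44 or 45, then ρ ≥ 1 − 0.717/47 > 0.9847 and θ < 0.2. So (8) gives E ≥ 0.9847·8.9²·0.9966 > 77.7. Also 2n(2n+3)/N² > 3.95, so M ≥ 16 + 3.95E. Hence

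$$M+4ND/y\ge16+6.91\cdot77.7>552\ge12N .$$

This proves (iii) and completes the proof of Proposition 4. ∎

For orientation, n = 30 gives λ ≈ 0.938 + 0.278i, μ ≈ 0.93, ρ² ≈ 0.96 and |r|² ≈ 0.98. These values are not used in the proof.

## 4. Proof of Theorem 3

We construct an infinite chain of regular simplices around a fixed vertex, in which no discarded vertex is an accumulation point of later vertices. Small bump functions then force the method to follow the chain.

Fix n ≥ 3. A *frame* is a tuple (x₁, …, xₙ) of unit vectors in ℝⁿ with xᵢ·xⱼ = 1/2 for i ≠ j. Equivalently, 0, x₁, …, xₙ are the vertices of a regular simplex with unit edges. Every frame is a basis, and any two frames differ by an orthogonal map.

The *flip* at index i replaces xᵢ by

$$x_i'=\frac2n\sum_{j\ne i}x_j-x_i .$$

This is the Nelder–Mead reflection of the vertex xᵢ. One checks that |xᵢ′| = 1 and xᵢ′·xⱼ = 1/2 for j ≠ i. So a flip takes frames to frames, and it is an involution.

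Call a word i₁i₂… in the letters 1, …, n *reduced* if consecutive letters differ. Given a starting frame, apply the corresponding flips in order. Let w_k be the vertex removed at step k, and let z_k be the vertex created at step k.

The next lemma is a version of Świerczkowski's theorem [10] that a chain of regular tetrahedra cannot close up.

**Lemma 5.**

1. *Along a reduced word, the starting vectors and z₁, z₂, … are pairwise distinct.*
2. *Two distinct reduced words of the same length, applied to the same frame, create different last vertices.*

*Proof.* Since 2/n is not an integer, there is a prime ℓ with a := |2/n|_ℓ > 1. Every vertex has rational coordinates in the basis given by the starting frame. Let ‖·‖ denote the largest ℓ-adic absolute value of these coordinates. The starting vectors have norm 1.

We claim that ‖z_k‖ = aᵏ. This is clear for k = 1. Suppose it holds up to k. Step k + 1 retains z_k, because the word is reduced, and all other vectors of the current frame have smaller norm. By the ultrametric inequality, the sum of the retained vectors has norm aᵏ, and hence ‖z_{k+1}‖ = aᵏ⁺¹. This proves part 1.

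For part 2, delete the common prefix of the two words. This leaves words i₁…i_m and j₁…j_m with i₁ ≠ j₁. The word i_m…i₁j₁…j_m is reduced. Apply it to the final frame of the first word. That frame contains the last vertex of the first word, and the last vertex created is that of the second word. By part 1 they differ. ∎

**Lemma 6.** *For any starting frame, there is an infinite reduced word such that no w_j is an accumulation point of the sequence (z_k).*

*Proof.* We use a counting argument of the kind used in pattern avoidance; see, for example, Rosenfeld [11].

Put L_j = j + 5. Let 2δ_j be the least distance between the last vertices created by two distinct reduced words of length L_j from a common frame. By Lemma 5, δ_j > 0. It does not depend on the frame, because all frames are congruent.

Call a reduced word of length k *good* if

$$|z_m-w_j|\ge\delta_j\qquad\text{whenever } j\ge1 \text{ and } j+L_j\le m\le k .$$

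Prefixes of good words are good. Let a_k be the number of good words of length k, with a₀ = 1. We prove by induction that a_{k+1} ≥ (3/2)a_k.

Each good word of length k has at least two reduced extensions by one letter. If an extension is not good, then |z_{k+1} − w_j| < δ_j for some j with j ≤ k + 1 − L_j.

Fix such a j. The prefix of length k + 1 − L_j is good, and it determines w_j. By the definition of δ_j, at most one continuation of that prefix by L_j letters creates its last vertex at distance less than δ_j from w_j. So at most $a_{k+1-L_j}$ extensions fail because of j.

By the induction hypothesis, $a_{k+1-L_j}\le(2/3)^{L_j-1}a_k$. Therefore

$$a_{k+1}\ge2a_k-a_k\sum_{j\ge1}\Big(\frac23\Big)^{j+4}=\Big(2-\frac{32}{81}\Big)a_k\ge\frac32a_k .$$

So good words of every length exist. By König's lemma there is an infinite word all of whose prefixes are good. It has the required property. ∎

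**Proof of Theorem 3.** Fix a frame and a word as in Lemma 6. Let V be the set of all vectors occurring in the resulting frames. It lies on the unit sphere.

By Lemmas 5 and 6, the w_j are distinct isolated points of V. Let U_j be the open ball around w_j whose radius is one third of the distance from w_j to V∖{w_j}. These balls are pairwise disjoint and have radius at most 1/3.

Choose $b_j\in C_c^\infty(U_j)$ with b_j(w_j) = 1. Choose η₁ > η₂ > … > 0 with $\eta_j\|b_j\|_{C^j}\le2^{-j}$. Choose a smooth function b₀ supported in |x| < 1/2, with b₀(0) = 0 and ∇b₀(0) ≠ 0. Put

$$\Phi=b_0+\sum_{j\ge1}\eta_jb_j .$$

The series converges in every Cᵐ norm. So Φ is smooth and compactly supported, and ∇Φ(0) ≠ 0. Moreover

$$f_\varepsilon(0)=0,\qquad f_\varepsilon(w_j)=1+\varepsilon\eta_j,$$

and f_ε = 1 at every point of V that is never removed.

Start the method from 0 together with the starting frame. Suppose that its first k − 1 steps were the first k − 1 flips.

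The current simplex contains both w_k and w_{k+1}, because i_{k+1} ≠ i_k. Each of its other nonzero vertices is either never removed or equal to some w_j with j ≥ k + 2. The same is true of z_k.

Hence w_k is the worst vertex, w_{k+1} is the second worst, and the reflection point is z_k. It satisfies

$$f_\varepsilon(0)<f_\varepsilon(z_k)<f_\varepsilon(w_{k+1}).$$

So the method accepts z_k without attempting an expansion. By induction it follows the chain forever. ∎

## 5. What remains open

Corollary 2 shows that the method does not converge on all strictly convex quadratics. Theorem 3 settles the corresponding question for smooth strongly convex functions in every dimension n ≥ 3. Three questions are not answered here.

- The case n = 2 with expansions remains open, even for x² + y².
- For exact quadratics, our proof covers only 20 ≤ n ≤ 45. The two ends of this range come from the two inequalities in Proposition 4(iii).
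- We do not show that the initial simplices leading to a wrong limit have positive measure.

## References

1. J. A. Nelder and R. Mead, A simplex method for function minimization, *Comput. J.* 7 (1965), 308–313.
2. J. C. Lagarias, J. A. Reeds, M. H. Wright and P. E. Wright, Convergence properties of the Nelder–Mead simplex method in low dimensions, *SIAM J. Optim.* 9 (1998), 112–147.
3. K. I. M. McKinnon, Convergence of the Nelder–Mead simplex method to a nonstationary point, *SIAM J. Optim.* 9 (1998), 148–158.
4. J. C. Lagarias, B. Poonen and M. H. Wright, Convergence of the restricted Nelder–Mead algorithm in two dimensions, *SIAM J. Optim.* 22 (2012), 501–532; arXiv:1104.0350.
5. M. H. Wright, Nelder, Mead, and the other simplex method, *Documenta Math.*, Extra Volume (2012), 271–276.
6. J. Larson, M. Menickelly and S. M. Wild, Derivative-free optimization methods, *Acta Numerica* 28 (2019); arXiv:1904.11585.
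7. L. Han and M. Neumann, Effect of dimensionality on the Nelder–Mead simplex method, *Optim. Methods Softw.* 21 (2006), 1–16.
8. A. Galántai, Convergence of the Nelder–Mead method, *Numer. Algorithms* 90 (2022); doi:10.1007/s11075-021-01221-7.
9. P. Diaconis and L. Miclo, On barycentric subdivision, with simulations, arXiv:1007.3385 (2010).
10. S. Świerczkowski, On chains of regular tetrahedra, *Colloq. Math.* 7 (1959), 9–10.
11. M. Rosenfeld, Another approach to non-repetitive colorings of graphs of bounded degree, *Electron. J. Combin.* 27 (2020).
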